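\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\title{On the subgroups of profinitely rigid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\wh{\widehat}
\def\G{\Gamma}
\def\La{\Lambda}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\Qb{\overline{\mathbb{Q}}}
\def\Zb{\overline{\mathbb{Z}}}
\def\O{\mathcal{O}}
\def\RR{\mathcal{R}}
\def\TT{\mathcal{T}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
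\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\begin{abstract}
We construct finitely presented groups that are profinitely rigid in the absolute sense and retract onto irreducible lattices of arbitrarily high rank. It follows that every finitely generated subgroup of $\PGL(2,\Qb)$ embeds in a profinitely rigid group. The proof recovers a curve of representations, and from it an action on a tree, from the finite quotients. We also exhibit a finitely generated, residually finite group that embeds in no profinitely rigid group.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\G$ be a finitely generated, residually finite group, with profinite completion $\wh\G$. One calls $\G$ {\em profinitely rigid (in the absolute sense)} when every finitely generated, residually finite group $\La$ with $\wh\La\cong\wh\G$ is isomorphic to $\G$. The first examples containing non-abelian free groups were found by Bridson, McReynolds, Reid and Spitler, among arithmetic Kleinian groups \cite{BMRS1} and Fuchsian triangle groups \cite{BMRS2}. Further examples are given in \cite{BR}, \cite{CW} and \cite{BRS}, and Xu \cite{Xu} has shown that lattices in $\PSL(2,\C)$ are distinguished from one another by their finite quotients; see \cite{Br} for a survey. All of these examples come from manifolds and orbifolds of dimension at most three.

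As is pointed out in \cite{BMRS1}, the representation-theoretic part of the method applies equally to lattices of higher rank. A group with the same finite quotients as such a lattice can be mapped to an arithmetic group \cite{Sp}. But there is then no known way to exclude the possibility that the image has infinite index. As far as we know, no profinitely rigid group in the literature even {\em contains} an irreducible lattice of higher rank. The main purpose of this article is to construct such groups. They are indexed by certain rings of $S$--integers, which we call admissible (Definition \ref{d:adm}). The ring $\Z[1/N]$ is admissible whenever $30$ divides $N$, and every finite set of algebraic numbers lies in an admissible ring.

\begin{restatable}{theorem}{main}\label{main}
Let $A$ be an admissible ring and let $t$ be an indeterminate. Then
\[ \G_A=\left\langle \SL(2,A),\ \begin{pmatrix}1&t\\0&1\end{pmatrix}\right\rangle<\SL(2,A[t]) \]
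is finitely presented and profinitely rigid in the absolute sense. So is $\G_A/\{\pm1\}$.
\end{restatable}

Setting $t=0$ retracts $\G_A$ onto $\SL(2,A)$. This is an irreducible lattice in a product of rank one groups, and the number of factors can be as large as we please. The following universal statement is an immediate consequence.

\begin{corollary}\label{c:embed}
Every finitely generated subgroup of $\SL(2,\Qb)$ or $\PGL(2,\Qb)$ embeds in a finitely presented linear group that is profinitely rigid in the absolute sense.
\end{corollary}

This applies to all Hilbert modular groups, to the groups $\SL(2,\Z[1/p])$, to all lattices in $\PSL(2,\C)$, and to the soluble Baumslag--Solitar groups. The groups $\G_A$ are quite unlike $3$--manifold groups. They contain free abelian groups of unbounded rank, although they have no infinite soluble normal subgroup. They are also incoherent, since they contain $\Z[1/6]\rtimes_{4/9}\Z$.

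The arguments of \cite{BMRS1,BMRS2} depend on Galois rigidity, which requires that there be only finitely many Zariski dense characters in $\SL(2,\C)$. In \cite{BMRS2}, a character variety of positive dimension is used only to tell two groups apart. The group $\G_A$ is not Galois rigid, and we use its character variety to reconstruct it. Suppose that $\wh\La\cong\wh\G_A$. By counting points over finite fields we show that the irreducible characters of $\La$ form an affine line over the fraction field $k$ of $A$. Thus $\La$ maps to $\SL(2,k[t])$. In the spirit of Culler and Shalen \cite{CS}, the single point at infinity gives an action of $\La$ on a tree, and the edge stabilizers have soluble image. An inequality of Euler characteristics, modelled on the one for Fuchsian groups in \cite[\S 3]{BMRS2}, shows that these stabilizers are as large as possible. In particular they contain many unipotent elements. This forces a vertex group to be arithmetic, which is the step that is unavailable for the lattice on its own. We obtain an epimorphism $\La\to\G_A$ and finish, as in \cite{BMRS1}, with the Hopf property.

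We do not settle whether $\SL(2,A)$ is itself profinitely rigid. Nor does our method reach groups such as $\SL(3,\Z)$, which do not embed in $\PGL(2,\C)$. However, some hypothesis is needed in Corollary \ref{c:embed}, as we show in \S\ref{s:neumann}.

\begin{restatable}{theorem}{poison}\label{t:poison}
There is a $2$--generator, residually finite group $H$ with the following property. If $\G$ is any finitely generated, residually finite group containing $H$, then there are continuum many pairwise non-isomorphic finitely generated, residually finite groups with profinite completion $\wh\G$.
\end{restatable}

\section{The groups $\G_A$ and their representations}\label{s:groups}

\subsection{Admissible rings}

Throughout, $k$ is a Galois extension of $\Q$ of degree $d$, with ring of integers $\O$.

\begin{definition}\label{d:adm}
The ring $A=\O[1/N]$ is {\em admissible} if
\begin{enumerate}
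\item[(A1)] $N$ is divisible by $30$ and by the discriminant of $k$;
\item[(A2)] $A$ is a principal ideal domain;
\item[(A3)] the elements $u^2+u^{-2}$, with $u\in A^\times$, generate $A$ as a ring.
\end{enumerate}
\end{definition}

By (A3), the squares of units generate $A$ as an additive group.

\begin{lemma}\label{l:adm}
Every finite subset of $\Qb$ lies in an admissible ring.
\end{lemma}

\begin{proof}
Choose $k$ containing the subset. For $1\ne\sigma\in\Gal(k/\Q)$, the condition $\sigma(y)\in\{\pm y,\pm y^{-1}\}$ defines a proper Zariski closed subset of the $\Q$--vector space $k$. So there is $y\in k^\times$ with $k=\Q(y^2+y^{-2})$. If $N$ is sufficiently divisible, then $A$ contains the subset, (A1) and (A2) hold, $y\in A^\times$, and $A=\Z[1/N][y^2+y^{-2}]$. Since $N^2+N^{-2}$ generates $\Z[1/N]$, we get (A3).
\end{proof}

Fix an admissible ring $A$ and put $L=\SL(2,A)$. We write $B(R)$ for the upper triangular subgroup of $\SL(2,R)$, and
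\[ x(\varphi)=\begin{pmatrix}1&\varphi\\0&1\end{pmatrix},\qquad h(u)=\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix},\qquad\text{so that}\quad h(u)x(\varphi)h(u)^{-1}=x(u^2\varphi). \]
We need the following classical results. The product in (i) is over the non-zero primes of $A$.

\begin{theorem}\label{t:classical}
\begin{enumerate}
\item[(i)] {\rm(Serre \cite{Se1})} $\wh L=\prod_\p\SL(2,A_\p)$.
\item[(ii)] {\rm(Serre \cite[\S3]{Se1})} Let $K$ be algebraically closed of characteristic $0$. Every finite dimensional representation of $L$ over $K$ agrees, on a subgroup of finite index, with an algebraic representation of $\prod_{\sigma\colon k\to K}\SL(2,K)$. Its first cohomology vanishes. Subgroups of finite index in $L$ have finite abelianization.
\item[(iii)] {\rm(Vaserstein \cite{Va}, see also \cite{Li})} The upper and lower elementary matrices with off-diagonal entry in a given non-zero ideal of $A$ generate a subgroup of finite index in $L$.
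\item[(iv)] {\rm(Ribet \cite[\S2]{Ri})} A closed subgroup of $\wh L$ that maps onto $\prod_\p\PSL(2,A/\p)$ is all of $\wh L$.
\item[(v)] {\rm(Schinzel \cite{Sc})} Let $T_0<k^\times$ be finitely generated. If $u\in k^\times$ is congruent to an element of $T_0$ modulo almost every prime of $k$, then $u\in T_0$.
\end{enumerate}
\end{theorem}

Ribet proves (iv) for the primes above one unramified rational prime $p\ge5$. The general case follows by Goursat's lemma, because the factors belonging to different $p$ have no simple quotient in common. By (i) and (A1), $L$ is perfect, and each of its non-trivial finite quotients maps onto some $\PSL(2,A/\q)$ with $A/\q$ of characteristic at least $7$.

\subsection{The amalgam}

Let $\G=\G_A$, and put
\[ T=h(A^\times),\qquad U=x(A),\qquad U_t=x(tA),\qquad P=T\ltimes U,\qquad W=P\ltimes U_t. \]
The $T$--conjugates of $x(t)$ generate $U_t$, so $\G=\langle L,W\rangle$. Nagao's theorem \cite[II.1.6]{Se2} states that
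\begin{equation}\label{e:nagao}
\SL(2,k[t])=\SL(2,k)*_{B(k)}B(k[t]).
\end{equation}
As $L\cap B(k)=W\cap B(k)=P$, it follows that
\[ \G=L*_PW. \]
The $S$--arithmetic group $L$ is finitely presented, and $P$ is finitely generated. The module $A\oplus tA$ is finitely generated over the monoid generated by $h(N)^{-1}$, so it is tame in the sense of Bieri and Strebel \cite{BS}, and hence $W$ is finitely presented. Therefore $\G$ is finitely presented. It is linear, and so residually finite. Since $[h(2),x(\varphi)]=x(3\varphi)$ and $3\in A^\times$, the group $\G$ is perfect and is normally generated by $L$.

\subsection{Representations}

Let $K$ be an algebraically closed field of characteristic $0$. Given $\sigma\colon k\to K$ and $\tau\in K$, let $\rho_{\sigma,\tau}\colon\G\to\SL(2,K)$ be obtained by applying $\sigma$ to coefficients and setting $t=\tau$. We refer to the family $(\rho_{\sigma,\tau})_{\tau\in K}$ as a {\em line} of representations.

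\begin{proposition}\label{p:reps}
\begin{enumerate}
\item Every non-trivial homomorphism $\G\to\SL(2,K)$ is conjugate to exactly one $\rho_{\sigma,\tau}$.
\item $\dim H^1(\G,\Ad\rho_{\sigma,\tau})=1$.
\item The module $\rho_{\sigma,\tau}\otimes\Sym^3\rho_{\sigma',\tau'}$ has no non-zero invariant vectors, and its first cohomology is non-zero if and only if $\sigma=\sigma'$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) A non-trivial representation $\rho$ is non-trivial on $L$. The only non-trivial finite perfect subgroup of $\SL(2,K)$ is the binary icosahedral group, which is not a quotient of $L$. So by Theorem \ref{t:classical}(ii) we may conjugate $\rho$ to agree with some $\sigma$ on a normal subgroup of finite index in $L$. For $g\in L$ the matrix $\sigma(g)^{-1}\rho(g)$ centralizes an irreducible group, so it is scalar. Since $L$ is perfect, $\rho|_L=\sigma$.

Now $\rho(U_t)$ centralizes $\sigma(U)$, and $U_t$ is $2$--divisible. So $\rho(x(ta))=x(\phi(a))$ for an additive map $\phi\colon A\to K$. Conjugating by $T$ gives $\phi(u^2a)=\sigma(u)^2\phi(a)$, whence $\phi(a)=\sigma(a)\tau$ with $\tau=\phi(1)$. The traces on $T$ determine $\sigma$, by (A3), and then $\tau$ is determined by Schur's lemma.

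For (2) and (3), let $M$ be one of the modules in question. Then $M^L=0$ and $H^1(L,M)=0$, so each class in $H^1(\G,M)$ has a unique representative that vanishes on $L$. Such cocycles correspond to cocycles on $W$ that vanish on $P$, that is, to $P$--equivariant cocycles $U_t\to M$. As $U$ centralizes $U_t$, these are the $T$--equivariant cocycles $c\colon U_t\to M^U$.

In (2), $M^U$ is a line on which $U_t$ acts trivially and $h(u)$ acts by $\sigma(u)^2$. As above, $c$ is determined by $c(x(t))$, which is arbitrary.

In (3), suppose that $\sigma\ne\sigma'$. Then $(\sigma\times\sigma')(A)$ is Zariski dense in $K^2$, so $M^U$ is a line on which $U_t$ acts trivially and $h(2)$ acts by $16$. Thus $c$ is additive and $4c=16c$, so $c=0$. If $\sigma=\sigma'$, then $M|_L=\Sym^4\oplus\Sym^2$, and $M^U$ has a basis $v_2,v_4$ with $h(u)v_j=\sigma(u)^jv_j$. The element $x(ta)$ acts as $\exp(\sigma(a)X)$, where $X$ preserves $M^U$ and raises weights by $2$. So $Xv_4=0$ and $Xv_2=\alpha v_4$ for some $\alpha\in K$, and
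\[ c(x(ta))=\sigma(a)v_2+\tfrac12\alpha\,\sigma(a)^2v_4 \]
is a non-zero equivariant cocycle.
\end{proof}

\subsection{Profinite epimorphisms and actions on trees}\label{ss:euler}

From here until the end of the proof that $\G$ is rigid, $\La$ is a finitely generated, residually finite group, and we fix an identification $\wh\La=\wh\G$. Note that $\La$ is perfect.

Each homomorphism from $\La$ to a finite group {\em corresponds} to one from $\G$, with the same image. The two kernels have the same profinite completion, and hence the same first Betti number $b_1$. A representation over $\Qb_p$ is {\em bounded} if it is conjugate into $\GL(n,\Zb_p)$. Bounded representations extend continuously to the profinite completion, so they too correspond. Corresponding representations have spaces of $1$--cocycles of the same dimension, because a cocycle on a finitely generated group with values in a bounded representation is bounded.

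\begin{lemma}\label{l:euler}
Let $\La'$ be a quotient of $\La$ that acts on a tree, without inversions and with finite quotient graph. Let $\La_v$ and $\La_e$ be the stabilizers of representatives of the orbits of vertices and edges. Let $f\colon\La'\to G$ be an epimorphism to a finite group, and let $f'\colon\G\to G$ be the corresponding epimorphism. Then
\[ \sum_e\frac1{|f(\La_e)|}-\sum_v\frac1{|f(\La_v)|}<\frac1{|f'(P)|}. \]
\end{lemma}

\begin{proof}
Write $s$ for the left-hand side and put $\G_0=\ker f'$. The quotient of the tree by $\ker f$ is a graph with first Betti number $1+|G|s$. Hence $b_1(\G_0)\ge1+|G|s$.

Consider the action of $\G_0$ on the Bass--Serre tree of $L*_PW$. The group $L\cap\G_0$ has finite abelianization. The commutator subgroup of $W\cap\G_0$ has finite index in $UU_t$, and together with $T\cap\G_0<L\cap\G_0$ it generates a subgroup of finite index in $W$. So every vertex group of $\G_0$ has trivial image in $H_1(\G_0,\Q)$. Thus $b_1(\G_0)$ is the first Betti number of the quotient graph:
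\[ b_1(\G_0)=1+|G|\left(\frac1{|f'(P)|}-\frac1{|f'(L)|}-\frac1{|f'(W)|}\right).\qedhere \]
\end{proof}

\section{Character varieties from finite quotients}\label{s:character}

\subsection{Recovering the line}

Given $\rho\colon\La\to\SL(2,k[t])$, we write $\rho^{\sigma,\tau}$ for its specialization along $\sigma\colon k\to K$ at $t=\tau$. Superscripts will always indicate representations of $\La$, and subscripts representations of $\G$.

\begin{proposition}\label{p:line}
There is a homomorphism $\rho\colon\La\to\SL(2,k[t])$, not all of whose traces are constant, with the following property. For $K$ algebraically closed of characteristic $0$, every $\rho^{\sigma,\tau}$ is irreducible, and every non-trivial homomorphism $\La\to\SL(2,K)$ is conjugate to exactly one of them.
\end{proposition}

\begin{proof}
Consider the affine scheme, of finite type over $\Z$, whose points in a ring $F$ are the homomorphisms $\La\to\SL(2,F)$. Because $\La$ is perfect, the trivial representation is an open and closed subscheme. Let $\RR_\La$ be its complement. The geometric points of $\RR_\La$ are irreducible representations, since a reducible one has soluble image. We use the standard facts about the irreducible locus \cite{Pr}. Over $\Q$, the quotient $X$ of $\RR_\La$ by conjugation is affine, its coordinate ring is generated by traces, and $\RR_\La\to X$ is a $\PGL(2)$--torsor. The associated Azumaya algebra $\mathcal A$ on $X$ receives a homomorphism from $\La$ to its elements of norm $1$. At each geometric point of $X$, this specializes to the representation with that character.

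Define $\RR_\G$ in the same way. By Proposition \ref{p:reps}(1), conjugating the $\rho_{\sigma,\tau}$ gives a morphism of $\Q$--schemes $\PGL(2)\times\A^1_k\to\RR_\G\otimes\Q$ that is bijective on geometric points. By Proposition \ref{p:reps}(2), the tangent spaces of the target have dimension $4$. So the target is smooth and the morphism is an isomorphism. Consequently, for almost all $p$, the scheme $\RR_\G\otimes\F_p$ is smooth of pure dimension $4$, and for each power $q$ of $p$ it has $|\PGL(2,\F_q)|\,q\,n(q)$ points over $\F_q$. Here $n(q)$ is the number of ring homomorphisms $\O\to\F_q$.

The schemes $\RR_\La$ and $\RR_\G$ have the same points in every finite ring, naturally in the ring. They therefore have the same complete local rings at closed points, and the last statement holds for $\RR_\La$ as well. Using Lang's theorem, we conclude that $X$ is a smooth affine curve over $\Q$, and that in almost every characteristic
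\begin{equation}\label{e:count}
|X(\F_q)|=q\,n(q).
\end{equation}

Suppose that $X$ has $c$ geometric components and $b$ geometric points at infinity. Choose a large prime $p$, and a power $q$ of $p$ such that $n(q)=d$ and the reductions of all these components and points are defined over $\F_q$. By Weil's theorem,
\[ c(q^j+1)-\sum_i\alpha_i^j-b=dq^j\qquad\text{for all }j\ge1, \]
where $|\alpha_i|=\sqrt q$ and the number of $\alpha_i$ is twice the sum of the genera of the components. Exponential functions of $j$ with distinct bases are linearly independent. So $c=d$, there are no $\alpha_i$, and $b=c$. Each component is affine and so has at least one point at infinity. Thus $X$ is geometrically a disjoint union of $d$ affine lines.

Now \eqref{e:count} says that, for almost all $p$, a Frobenius element at $p$ fixes exactly $n(p)$ components. By Chebotarev's theorem, the Galois action on the components has the character of the regular representation of $\Gal(k/\Q)$. So $X$ is connected, with field of constants $k$. Its point at infinity is then rational over $k$, and $X\cong\A^1_k$. We identify its coordinate ring with $k[t]$.

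Since $\Br(k[t])=\Br(k)$ \cite[Thm 7.5]{AG}, we have $\mathcal A\otimes k(t)\cong D\otimes_kk(t)$ for a quaternion algebra $D$ over $k$. If $D$ were a division algebra, then $D\otimes_kk((1/t))$ would be one too, and its elements of norm $1$ would have traces without a pole at infinity. All traces of $\La$ would then be constant, whereas they generate $k[t]$. So $D$ is split. The order $\mathcal A$ preserves a $k[t]$--lattice in $k(t)^2$, and a basis of this lattice gives $\rho$.
\end{proof}

\subsection{Integrality}

For $p\nmid N$, each line of representations of $\G$ over $\Qb_p$ contains a bounded one, namely $\rho_{\sigma,0}$. We need to know that the correspondence of bounded representations does not mix up the lines.

\begin{lemma}\label{l:match}
Let $p\nmid N$. For every $\sigma\colon k\to\Qb_p$ some $\rho^{\sigma,\tau}$ is bounded. Moreover, there is a permutation $\sigma\mapsto\sigma^*$ of the embeddings such that every bounded $\rho^{\sigma,\tau}$ corresponds to a conjugate of some $\rho_{\sigma^*,\tau^*}$.
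\end{lemma}

\begin{proof}
Suppose that $\rho^{\sigma,\tau_0}$ is bounded, and conjugate the whole line so that it takes values in $\SL(2,\Zb_p)$. Fix $j$. For $\tau$ sufficiently close to $\tau_0$, the representation $\rho^{\sigma,\tau}$ is integral and congruent to $\rho^{\sigma,\tau_0}$ modulo $p^j$ on generators, and hence on all of $\wh\La$. The line containing a representation of $\G$ is determined by the traces of finitely many elements of $T$, and these traces take only finitely many values. Taking $j$ large, we see that for all $\tau$ near $\tau_0$ the corresponding representations of $\G$ lie on one line.

Let $z(\tau,\tau')$ be the dimension of the space of $1$--cocycles of $\La$ with values in the $8$--dimensional module $\rho^{\sigma,\tau}\otimes\Sym^3\rho^{\sigma,\tau'}$. By Proposition \ref{p:reps}(3), two bounded representations $\rho^{\sigma,\tau}$ and $\rho^{\sigma,\tau'}$ correspond to points on the same line for $\G$ if and only if $z(\tau,\tau')>8$. This inequality therefore holds near $(\tau_0,\tau_0)$. It is a Zariski closed condition, because cocycles are the solutions of linear equations whose coefficients are polynomials in $\tau$ and $\tau'$. So it holds everywhere.

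We thus obtain a well-defined map $\sigma\mapsto\sigma^*$ on the set of those $\sigma$ for which some $\rho^{\sigma,\tau}$ is bounded. It is onto the set of all $d$ embeddings, since each $\rho_{\sigma^*,0}$ is bounded. Hence it is defined everywhere and is bijective.
\end{proof}

\begin{corollary}\label{c:integral}
If $\lambda\in\La$ and $\tr\rho(\lambda)$ lies in $k$, then it lies in $A$.
\end{corollary}

\begin{proof}
By the lemma, its image under every embedding $k\to\Qb_p$ with $p\nmid N$ is integral.
\end{proof}

\section{Profinite rigidity of $\G_A$}\label{s:rigid}

We can now prove the main theorem, which we restate.

\main*

Let $\La'=\rho(\La)$, and consider its action on the Bass--Serre tree of \eqref{e:nagao}. There is no fixed vertex, because $\rho$ is irreducible and has non-constant traces. As $\La'$ is finitely generated, there is a minimal invariant subtree $\TT$, and it has finitely many orbits of edges. Every vertex of $\TT$ has valence at least $2$. The quotient graph is a tree, because $\La'$ is perfect. We first determine this graph and its edge groups, and then the vertex groups.

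\subsection{The edge groups}

Let $e$ be an edge of $\TT$. Its stabilizer is $\La_e=\La'\cap gB(k)g^{-1}$ for some $g\in\SL(2,k[t])$. Put $C_e=g^{-1}\La_eg<B(k)$. Let $T_e$ be the group of upper left entries of elements of $C_e$, and let $E_e\subset k$ be the $\Q$--span of $\{a: x(a)\in C_e\}$. If $u\in T_e$ then $u+u^{-1}\in A$, by Corollary \ref{c:integral}. Since $A$ is integrally closed, $T_e<A^\times$.

We may choose $g$ so that
\begin{equation}\label{e:shape}
C_e\subset x(E_e)\,h(T_e).
\end{equation}
If $T_e\subset\{\pm1\}$, this is seen by squaring elements. Otherwise, multiply $g$ by an element of $x(k)$ to arrange that $h(u)\in C_e$ for some $u$ with $u^2\ne1$. If $x(a)h(u')\in C_e$, then taking a commutator with $h(u)$ shows that $(u^2-1)a\in E_e$. Multiplication by $u^2-1$ is a bijection of $E_e$, so $a\in E_e$.

For a large prime $p$ and a positive integer $r$, let $f$ be the reduction of $\La'$ modulo $(p,t^r)$, and let $f'$ be the corresponding homomorphism on $\G$. Finitely many matrices, independent of $p$, will be singled out below. We take $r$ larger than the degrees of their entries, and $p$ sufficiently large. Write $T_p$ and $T_{e,p}$ for the images of $A^\times$ and $T_e$ in $(\O/p\O)^\times$.

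\begin{lemma}\label{l:sizes}
$|f(\La_e)|\le p^{\dim E_e}|T_{e,p}|$ and $|f'(P)|\ge p^d|T_p|$.
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{e:shape}. For the second, note that each $\rho^{\sigma,0}$, with $\sigma\colon k\to\Qb_p$, is integral, and that its reduction to $\overline\F_p$ factors through $f$. By Lemma \ref{l:match}, the corresponding representation of $\G$ restricts on $L$ to a conjugate of $\sigma^*$, and $\sigma^*$ runs through all the embeddings. The reduction of $\sigma^*\colon L\to\SL(2,\Zb_p)$ is irreducible, so it is determined up to conjugacy by its character, and hence it factors through $f'$. As $p$ is unramified in $k$, it follows that $L\to\SL(2,\O/p\O)$ factors through $f'$. The image of $P$ in this group has order $p^d|T_p|$.
\end{proof}

\begin{lemma}\label{l:big}
For every edge $e$ of $\TT$, we have $E_e=k$ and $T_e$ is infinite.
\end{lemma}

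\begin{proof}
Collapsing the edges outside the orbit of $e$ gives a splitting $\La'=Y_1*_{\La_e}Y_2$, and $Y_i\ne\La_e$ by minimality. Choose $y_i\in Y_i\smallsetminus\La_e$. The matrix $g^{-1}y_ig$ is not a constant upper triangular matrix, and this remains true modulo $(p,t^r)$. So $f(Y_i)\ne f(\La_e)$. The index $[f(Y_i):f(\La_e)]$ is not $2$, for otherwise $\La'$ would map onto $\Z/2\Z$. So both indices are at least $3$. Applying Lemma \ref{l:euler} to this splitting gives $3|f(\La_e)|>|f'(P)|$. By Lemma \ref{l:sizes},
\[ 3\,p^{\dim E_e}|T_{e,p}|>p^d|T_p|. \]
Since $T_{e,p}\subset T_p$, we get $\dim E_e=d$. Then $3|T_{e,p}|>|T_p|$, and $|T_p|\to\infty$ as $p\to\infty$ because $2\in A^\times$. So $T_e$ is infinite.
\end{proof}

\begin{proposition}\label{p:one}
There is only one orbit of edges in $\TT$, and $T_e=A^\times$.
\end{proposition}

\begin{proof}
Let $e$ be an edge of $\TT$ at a vertex $v$. We claim that $\La_v$ contains a unipotent element that is not in $\La_e$. Let $e'$ be another edge of $\TT$ at $v$. After conjugating, we may assume that $\La_e=\La'\cap B(k)$, and that $\La_v$ lies in $\SL(2,k)$ or in $B(k[t])$.

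In the first case, $\La_{e'}$ lies in a Borel subgroup of $\SL(2,k)$ other than $B(k)$. It contains a non-trivial unipotent element by Lemma \ref{l:big}, and this element is not in $B(k)$. In the second case, $\La_{e'}<x(\varphi)B(k)x(\varphi)^{-1}$ for some non-constant $\varphi$. By Lemma \ref{l:big} there are elements of $\La_e$ and $\La_{e'}$ whose upper left entries $u$ and $u'$ have infinite order. Their commutator is $x(\psi)$, where
\[ \psi\equiv\pm(u^2-1)(u'^2-1)\varphi\pmod k. \]
So $\psi$ is non-constant, and the claim is proved.

The image of this unipotent element under $f$ has order $p$ and lies outside $f(\La_e)$. Hence $[f(\La_v):f(\La_e)]\ge p$. Each edge has two ends, so Lemmas \ref{l:euler} and \ref{l:sizes} give
\[ \Big(1-\frac2p\Big)\sum_e\frac1{p^d|T_{e,p}|}\ \le\ \Big(1-\frac2p\Big)\sum_e\frac1{|f(\La_e)|}\ <\ \frac1{p^d|T_p|}, \]
where $e$ runs over the orbits of edges. Thus $\sum_e[T_p:T_{e,p}]<2$. So there is a single orbit, and $T_{e,p}=T_p$ for almost all $p$. By Theorem \ref{t:classical}(v), $T_e=A^\times$.
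\end{proof}

\subsection{The vertex groups}

After conjugating $\rho$, we now have $\La'=V*_CW'$, where
\[ V=\La'\cap\SL(2,k),\qquad C=\La'\cap B(k),\qquad W'=\La'\cap B(k[t]), \]
and $V\ne C\ne W'$.

\begin{lemma}\label{l:W}
After a further conjugation, $V<L$, $C=T\ltimes x(I)$ and $W'=T\ltimes x(J)$. Here $I$ is a non-zero ideal of $A$, and $J=I\oplus J'$ for a non-zero free $A$--module $J'\subset k[t]$ of finite rank. In particular, $V$ is a retract of $\La'$.
\end{lemma}

\begin{proof}
The group $V$ contains non-trivial unipotent elements of two different Borel subgroups, so it is absolutely irreducible. Its traces lie in $A$. So its $A$--span is an order, and it preserves an $A$--lattice in $k^2$. By (A2), this lattice has a basis whose first vector spans the line fixed by $B(k)$. Conjugating by an upper triangular element of $\GL(2,k)$, we may therefore assume that $V<L$. By Proposition \ref{p:one}, $C$ contains an element $x(a)h(2)$ with $a\in A$. Since $3\in A^\times$, we can conjugate by an element of $U$ to arrange that $h(2)\in C$.

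Let $J=\{\varphi\in k[t]:x(\varphi)\in W'\}$. Conjugation by $C$ shows that $J$ is closed under multiplication by squares of units, so it is an $A$--module. Every element of $W'$ has the form $x(\varphi)h(u)$, with $u\in A^\times$ by Corollary \ref{c:integral}. Its commutator with $h(2)$ shows that $3\varphi\in J$, and so $\varphi\in J$ and $h(u)\in W'$. Thus $W'=T\ltimes x(J)$ and $C=T\ltimes x(I)$, where $I=J\cap k$. This is an ideal of $A$ because $C<L$, and it is non-zero by Lemma \ref{l:big}.

Since $\La'$ is finitely generated, the normal form theorem for amalgams shows that $W'$ is generated by $C$ and finitely many further elements. So $J/I$ is a finitely generated $A$--module. It is non-zero and embeds in $k[t]/k$, so it is free by (A2). This gives $J'$. Killing $x(J')$ retracts $W'$ onto $C$, and hence retracts $\La'$ onto $V$.
\end{proof}

\begin{lemma}\label{l:V}
$V=L$.
\end{lemma}

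\begin{proof}
Take $\gamma\in V\smallsetminus C$ and write $\gamma=bwb'$, where $b,b'\in B(k)$ and $w$ is the Weyl element. As $V$ contains $x(I)$ and $\gamma x(I)\gamma^{-1}$, the group $b^{-1}Vb$ contains all upper and lower elementary matrices with off-diagonal entry in some non-zero ideal. By Theorem \ref{t:classical}(iii), and because $b^{-1}Lb$ is commensurable with $L$, the group $V$ has finite index in $L$. By Theorem \ref{t:classical}(i) and (iv), it remains to show that $V$ maps onto every finite product of the groups $\PSL(2,A/\p)$. These are non-abelian simple groups, so it is enough to treat one or two factors.

The image of $V$ in $\SL(2,A/\p)$ is non-trivial, since it contains $h(2)$. It is a quotient of $\La$, by Lemma \ref{l:W}, and hence of $\G$. As $L$ normally generates $\G$, it contains a non-trivial quotient $Q$ of $L$. The group $Q$ is perfect and maps onto some $\PSL(2,A/\q)$ of characteristic at least $7$. By Dickson's classification, $Q$ is therefore isomorphic to $\SL(2,F)$ for a subfield $F$ of $A/\p$, and $|F|=|A/\q|$. Thus $\p$ and $\q$ lie over the same rational prime. Since $k$ is Galois, $F=A/\p$. So $V$ maps onto $\SL(2,A/\p)$.

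Suppose that $V$ does not map onto $\PSL(2,A/\p)\times\PSL(2,A/\p')$. By Goursat's lemma, its image is the graph of an isomorphism. Such an isomorphism is induced, up to conjugation in $\PGL(2,A/\p')$, by an isomorphism of fields $\iota\colon A/\p\to A/\p'$. Thus $\iota$ carries $(\tr\gamma)^2$ modulo $\p$ to $(\tr\gamma)^2$ modulo $\p'$, for every $\gamma\in V$. Taking $\gamma\in T$ and using (A3), we find that $\iota(a+\p)=a+\p'$ for all $a\in A$. Hence $\p=\p'$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{c:embed}}

We saw in \S\ref{s:groups} that $\G$ is finitely presented. By Lemmas \ref{l:W} and \ref{l:V}, we have $V=L$, $C=P$ and $J=A\oplus J'$. An epimorphism of $A$--modules $J'\to tA$ gives an epimorphism $W'\to W$ that is the identity on $P$. So we have epimorphisms
\[ \La\longrightarrow\La'=L*_PW'\longrightarrow L*_PW=\G. \]
The composite induces a continuous epimorphism $\wh\La\to\wh\G\cong\wh\La$. Finitely generated profinite groups are Hopfian \cite[Prop 2.5.2]{RZ}, so this map is injective. As $\La$ is residually finite, $\La\to\G$ is an isomorphism. Thus $\G$ is profinitely rigid.

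The group $\G/\{\pm1\}$ is finitely presented and linear, and its profinite completion is $\wh\G/\{\pm1\}$. Let $\Delta$ be a finitely generated, residually finite group with this completion, and let $\widetilde\Delta$ be its preimage in $\wh\G$. The natural map from the profinite completion of $\widetilde\Delta$ to $\wh\G$ is injective on $\{\pm1\}$ and is an isomorphism modulo $\{\pm1\}$. So it is an isomorphism, and $\widetilde\Delta\cong\G$. The centre of $\G$ is $\{\pm1\}$, so $\Delta\cong\G/\{\pm1\}$. This proves Theorem \ref{main}.

By Lemma \ref{l:adm}, a finitely generated subgroup of $\SL(2,\Qb)$ lies in $\SL(2,A)<\G_A$ for some admissible $A$. Likewise, a finitely generated subgroup of $\PGL(2,\Qb)=\PSL(2,\Qb)$ lies in some $\G_A/\{\pm1\}$. This proves Corollary \ref{c:embed}.\qed

\section{A group that embeds in no profinitely rigid group}\label{s:neumann}

In this section we prove Theorem \ref{t:poison}, using a group of B.~H.~Neumann \cite{Ne}. Pyber \cite{Py} used groups of this type to produce uncountably many groups with the same profinite completion. The point here is that such a family can be built around any overgroup.

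\poison*

\begin{proof}
Let $\Pi=\prod_n\Alt(n)$ and $\Sigma=\bigoplus_n\Alt(n)$, where $n$ runs over the odd integers $n\ge5$. Let $\alpha,\beta\in\Pi$ have coordinates $\alpha_n=(1\,2\,\cdots\,n)$ and $\beta_n=(1\,2\,3)$, and put $H=\langle\alpha,\beta\rangle$. Neumann showed that $\Sigma<H$.

For an infinite set $J$ of indices, let $\beta_J\in\Pi$ agree with $\beta$ on $J$ and be trivial elsewhere. Let $S_J$ be the group generated by $\Sigma$ and the elements $\alpha^i\beta_J\alpha^{-i}$, $i\in\Z$. A word in these elements lies in $\Sigma$ if and only if it is a relation among the $3$--cycles $(i{+}1,\,i{+}2,\,i{+}3)$ on $\Z$. So $S_J/\Sigma$ is the finitary alternating group on $\Z$, which is infinite and simple. Hence $S_J$ and $\Sigma$ have the same image under every homomorphism from $S_J$ to a finite group. Applying this to product homomorphisms, we see that two homomorphisms from $S_J$ to a finite group coincide if they agree on $\Sigma$.

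Now let $\G$ be a finitely generated, residually finite group containing $H$. Since $\wh\Sigma=\Pi$, the inclusion of $\Sigma$ extends to a continuous homomorphism $\iota\colon\Pi\to\wh\G$. Its kernel is a closed normal subgroup that meets $\Sigma$ trivially, so $\iota$ is injective. By continuity, $\iota$ commutes with conjugation by $\alpha$. Define
\[ \G_J=\langle\G,\iota(\beta_J)\rangle<\wh\G. \]
This group is finitely generated and residually finite, and it contains $\iota(S_J)$. Let $\theta$ be a homomorphism from $\G_J$ to a finite group, and let $\theta'$ be the continuous extension of $\theta|_\G$ to $\wh\G$. Then $\theta$ and $\theta'$ agree on $\Sigma$, hence on $\iota(S_J)$, and hence on $\G_J$. So the inclusion of $\G_J$ in $\wh\G$ identifies $\wh\G$ with $\wh{\G_J}$.

Each $\G_J$ is countable and the elements $\iota(\beta_J)$ are distinct, so there are continuum many distinct subgroups $\G_J$. It remains to see that only countably many of them are isomorphic to a given group $\Delta$. For each of these, choose an isomorphism $\G_J\to\Delta$ and restrict it to $\G$. There are only countably many homomorphisms $\G\to\Delta$. If $J$ and $J'$ give the same one, then there is an isomorphism $\G_J\to\G_{J'}$ that fixes $\G$ pointwise. This extends to a continuous automorphism of $\wh\G$, which must be the identity. So $\G_J=\G_{J'}$.
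\end{proof}

\end{document}
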